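\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fI}{\mathfrak I}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\fl}{fl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Amenability of subgroups of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
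We prove that a unital $C^*$-algebra is of type I if and only if every subgroup of its unitary group is amenable in the norm topology, and that otherwise the unitary group contains a discrete free subgroup. It follows that every group is amenable for the topology of uniform convergence on its unitary representations of a fixed finite dimension, and that a locally compact group satisfying Chu duality is amenable.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be a unital $C^*$-algebra. We give its unitary group $U(A)$, and each subgroup of it, the norm topology. A topological group is \emph{amenable} if each of its continuous affine actions on a non-empty compact convex set has a fixed point. Equivalently, there is an invariant mean on its bounded right uniformly continuous functions.

Thom \cite{thom} discovered non-trivial words in $\F_2$ which are uniformly close to the identity on $U(n)\times U(n)$. Such words are now called almost laws. He used them to produce convergent sequences in the Bohr topology and to show that $\F_2$ fails Chu duality. In the language of $C^*$-algebras, his result says that the unitary group of $M_n(C(X))$ has no discrete non-abelian free subgroup. For which algebras is this so? And is the absence of discrete free subgroups explained by an invariant mean, as in von Neumann's problem? The following theorem answers both questions.

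\begin{theorem}\label{main}
For a unital $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is of type I.
\item Every subgroup of $U(A)$ is amenable.
\item Every discrete subgroup of $U(A)$ is elementary amenable.
\item $U(A)$ has no discrete subgroup isomorphic to $\F_2$.
\end{enumerate}
\end{theorem}

Type I algebras include all subhomogeneous algebras, and also algebras with infinite-dimensional irreducible representations, such as the Toeplitz algebra. The force of (2) lies in the word \emph{every}. Outside the locally compact world, amenability does not pass to closed subgroups: the unitary group of the CAR algebra is amenable and contains a discrete free group \cite[Section 4.1]{ast}.

Subsequent work on almost laws has dealt with their rate of convergence \cite{et,yeh} and with applications to heights \cite{chl}. The earlier results closest to (2) concern whole unitary groups over one-dimensional spaces. Malliavin and Malliavin \cite{mm} constructed invariant means on path and loop groups; see Pestov \cite{pes}. Alekseev, Schmidt and Thom \cite{ast} deduced that $U(A)$ is amenable for limits of one-dimensional noncommutative CW complexes, and Pestov and Schneider \cite{ps} treated co-compact subgroups. Amenability of $C(X,U(n))$ in general was asked by Carey and Grundling \cite{cg}, and the case $X=[0,1]^2$ is left open in \cite{ast}. This special case of (2) is one of the four ingredients of our proof.

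For words, the theorem has the following consequence.

\begin{corollary}\label{folner}
Let $n\in\N$ and $\varepsilon>0$. There are a non-empty finite set $\Phi\subset\F_2$ and, for each generator $s$, a permutation $\sigma_s$ of $\Phi$ such that all but $\varepsilon|\Phi|$ words $w\in\Phi$ satisfy
$$\|(sw)(u,v)-\sigma_s(w)(u,v)\|\le\varepsilon\quad\text{for all }u,v\in U(n).$$
\end{corollary}

Thus $\F_2$ has F\o lner sets up to almost laws. As it has no genuine F\o lner sets, some of the words $\sigma_s(w)^{-1}sw$ are non-trivial when $\varepsilon$ is small, and we recover Thom's theorem.

To prove that (1) implies (2), we cut a closed subgroup $G\subset U(A)$ into three layers. In Section \ref{discrete} we show that $G$ is elementary amenable modulo the subgroup generated by its small elements. This also proves (3). In Section \ref{small} we show that small elements commute modulo the one-parameter subgroups of $G$. This holds in every $C^*$-algebra and replaces Cartan's closed subgroup theorem, which fails in infinite dimensions. The last layer is generated by the one-parameter subgroups. We treat the model case of maps from a cube to a compact Lie group in Section \ref{maps}, and reduce the general case to it in Section \ref{lie}. We use the standard permanence properties of amenability \cite[Proposition 4.1]{gh}; in particular a subgroup is amenable if and only if its closure is.

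The remaining implications are quick. Clearly each of (2) and (3) implies (4). Suppose that $A$ is not of type I. By the theorem of Glimm and Sakai \cite[Section 6.7]{ped}, some subalgebra of $A$ maps onto the CAR algebra, and we may take this subalgebra to contain the unit. The unitary group of the CAR algebra is connected, so the two generators of the discrete free group mentioned above lift to unitaries in $A$. A quotient map does not increase norms. Hence the lifts generate a discrete free group, and (4) fails.

\section{Groups modulo small elements}\label{discrete}

We write $[g,h]=ghg^{-1}h^{-1}$ and $\ell(g)=\|1-g\|$. Ideals are closed and two-sided. If $I$ is an ideal or $\pi$ a representation, then $\ell_I(g)$ and $\ell_\pi(g)$ denote the norm of $1-g$ in $A/I$ and in $\pi$. Since $\ell([g,h])=\|(g-1)(h-1)-(h-1)(g-1)\|=\|gh-hg\|$, we have
\begin{equation}\label{comm}
\ell([g,h])\le2\ell(g)\ell(h)\quad\text{and}\quad\ell([g,h])\le2\min\{\ell(g),\ell(h)\}.
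\end{equation}
Combining words by means of these inequalities goes back to proofs of Jordan's theorem, and it is the mechanism of \cite{thom}.

The type I hypothesis is used only through the following fact \cite[Sections 4.4, 4.5]{dix}. A non-zero type I algebra has a non-zero ideal $J$ with continuous trace. For such an ideal the spectrum $\widehat J$ is locally compact Hausdorff, the function $\pi\mapsto\|\pi(x)\|$ lies in $C_0(\widehat J)$ for every $x\in J$, and the elements whose rank is bounded on $\widehat J$ are dense in $J$.

\begin{lemma}\label{local}
Let $\pi$ be a unitary representation of a group $H=\langle g_1,\dots,g_r\rangle$ such that each $\pi(g_i)-1$ has essential norm less than $\delta\le1/2$. Then $H$ has a normal subgroup $M$ such that $H/M$ is virtually nilpotent and $M$ is normally generated by finitely many elements $x=[k,c]$, where $k\in H$, the element $c$ is a commutator of conjugates of generators, and $\ell_\pi(x)\le20\delta$.
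\end{lemma}

\begin{proof}
Split the Hilbert space as $\mathcal H_1\oplus\mathcal H_2$, where $\mathcal H_1$ is a sum of finite-dimensional subrepresentations and $\mathcal H_2$ has none. Choose a finite-dimensional invariant subspace $V\subset\mathcal H_1$ such that $\ell(g_i)<\delta$ on $\mathcal H_1\ominus V$ for all $i$.

On $\mathcal H_2$ write $\pi(g_i)-1=F_i+R_i$ with $F_i$ of finite rank and $\|R_i\|<\delta$. The representation on $\mathcal H_2$ is weakly mixing, so there is $h\in H$ for which all $F_i\pi(h)F_j$ and $F_j\pi(h)^{-1}F_i$ have norm less than $\delta/2$. Put $c_{ij}=[g_i,hg_jh^{-1}]$. Expanding the product gives $\ell(c_{ij})\le10\delta$ on $\mathcal H_2$. By \eqref{comm}, the same bound holds on all of $V^\perp$. The $c_{ij}$ normally generate $[H,H]$, because modulo them $H$ commutes with $hHh^{-1}=H$.

Let $H_0$ be generated by the elements $k$ with $\ell(k)<\delta$ on $V$. It is normal, and it has finite index because $U(V)$ is compact. Put $M=[H_0,[H,H]]$. Then $H/M$ is virtually nilpotent, and $M$ is generated by the elements $[k,c]$ with $k$ as above and $c$ conjugate to some $c_{ij}$. They satisfy $\ell_\pi\le20\delta$ by \eqref{comm}. Since $H/M$ is finitely presented, finitely many of them generate $M$ normally.
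\end{proof}

\begin{proposition}\label{margulis}
Let $A$ be of type I, let $G\subset U(A)$ be a subgroup, and let $\varepsilon>0$. Let $G_\varepsilon$ be the normal subgroup generated by the elements with $\ell(g)<\varepsilon$. Then the abstract group $G/G_\varepsilon$ is elementary amenable.
\end{proposition}

\begin{proof}
Let $R/G_\varepsilon$ be the largest elementary amenable normal subgroup of $G/G_\varepsilon$. Then $G/R$ has no non-trivial elementary amenable normal subgroup, and we must show that $R=G$.

For an ideal $I$, let $G(I,\eta)$ be generated by the elements with $\ell_I(g)<\eta$. By \eqref{comm}, its commutator subgroup lies in $G(I,2\eta^2)$. So the condition $G(I,\eta)\subset R$ does not depend on $\eta\in(0,1/2)$. Call $I$ \emph{admissible} if it holds. The zero ideal is admissible. So is the closure $I$ of the union of a chain $(I_\alpha)$ of admissible ideals, since $\ell_I=\inf\ell_{I_\alpha}$. Let $I$ be a maximal admissible ideal. If $I=A$, we are done. Otherwise choose $J\supsetneq I$ such that $J/I$ has continuous trace. We show that $J$ is admissible, which is a contradiction.

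Put $\delta=1/300$ and $\eta=1/10$. Let $H$ be generated by $g_1,\dots,g_r\in G$ with $\ell_J(g_i)<\delta$. It suffices to show that the image of $H$ in $G/R$ is virtually solvable. Indeed, the image of $G(J,\delta)$ is then an elementary amenable normal subgroup, hence trivial.

For a set $U$ of irreducible representations of $A/I$, let $H(U,t)$ be generated by the $x\in H$ with $\ell_\pi(x)\le t$ for all $\pi\in U$. Each $g_i-1$ is within $\delta$ of $J$. Hence $H=H(U_0,\eta)$, where $U_0$ is the complement of some compact subset $Z$ of the spectrum of $J/I$. For $\pi\in Z$, take $M$ and its finitely many normal generators $x$ from Lemma \ref{local}. We have $\ell_J(x)\le4\delta$, so $x-1=j+y$ with $j\in J$ and $\|y\|<5\delta$. Then $\|\pi'(j)\|<25\delta$ for $\pi'=\pi$, and hence for all $\pi'$ near $\pi$. Thus $M\subset H(U,\eta)$ for a neighborhood $U$ of $\pi$.

Cover $Z$ by finitely many such sets $U_1,\dots,U_s$, and let $M$ now denote the intersection of the corresponding subgroups. Then $H/M$ is virtually nilpotent and $M\subset H(U_t,\eta)$ for $0\le t\le s$. By \eqref{comm},
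$$\big(H(U,\eta)\cap H(U',\eta)\big)''\subset H(U\cup U',2\eta)'\subset H(U\cup U',\eta),$$
where primes on groups denote derived subgroups. So the $2s$-th derived subgroup of $M$ lies in $G(I,2\eta)\subset R$, as required.
\end{proof}

If $G$ is discrete, then $G_\varepsilon$ is trivial for small $\varepsilon$. Hence (1) implies (3) in Theorem \ref{main}.

\section{Commutators of small elements}\label{small}

The \emph{Lie algebra} of a closed subgroup $G\subset U(A)$ is the set $\fL$ of skew-adjoint $X\in A$ with $e^{tX}\in G$ for all $t\in\R$. By the Trotter formulas it is a closed real Lie algebra, and it is normalized by $G$. In general $\exp\fL$ is not a neighborhood of the identity in $G$. The next result says that the defect is abelian. For matrices it belongs to the circle of ideas around Jordan's theorem; compare \cite{bw}.

\begin{proposition}\label{cartan}
There is an absolute constant $r>0$ with the following property. If $A$ is any unital $C^*$-algebra, $G\subset U(A)$ is a closed subgroup with Lie algebra $\fL$, and $g,k\in G$ satisfy $\ell(g),\ell(k)<r$, then $[k,g]\in\exp\fL$.
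\end{proposition}

\begin{proof}
All constants in this proof are absolute, and $*$ denotes the Baker--Campbell--Hausdorff product.

\emph{Step 1: reduction.} Let $\mathfrak M$ be the normalizer of $\fL$ among the skew-adjoint elements. It contains the logarithm of every small $g\in G$, because $\ad\log g$ is a power series in $\Ad g-1$. In the Banach--Lie algebra $\fm=\mathfrak M/\fL$ we have $\|[x,y]\|\le2\|x\|\|y\|$, and every $e^{\ad x}$ is an isometry. Let $S\subset\fm$ be the image of
$$\{X\in\mathfrak M:\|X\|<1/100,\ e^X\in G\}.$$
If $X,X'\in\mathfrak M$ have norm less than $1/100$ and $X-X'\in\fL$, then $(-X)*X'\in\fL$. So membership in $S$ can be tested on any lift of norm less than $1/100$. It follows that $S$ is closed in the ball of radius $1/100$, that it is stable under integer multiples and $*$ near $0$, and that it contains no segment $[0,1]\,\xi$ with $\xi\ne0$.

Let $\theta$ be the isometric automorphism of $\fm$ induced by $\Ad k$. It preserves $S$. Put $\Delta=\theta-1$; we may assume $\|\Delta\|\le1/10$. The image of $\log[k,g]$ in $\fm$ is $\theta x*(-x)$, where $x$ is the image of $\log g$. So it suffices to show that $\Delta x=0$ for all small $x\in S$. Assume otherwise. We shall find a segment in $S$.

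\emph{Step 2: a very small element which is still moved by $\theta$.} For $x\ne0$ put $\lambda(x)=\|\Delta x\|/\|x\|$. From $n\Delta x=(\theta^n-1)x-\sum_{j<n}(\theta^j-1)\Delta x$ we get $\|\Delta x\|\le2\|x\|/n+n\|\Delta^2x\|/2$. The choice $n=\lceil4/\lambda(x)\rceil$ gives the Landau--Kolmogorov inequality
\begin{equation}\label{lk}
\|\Delta x\|^2\le5\|x\|\,\|\Delta^2x\|.
\end{equation}
Write $(x+y)*(-x)=y+\Psi(x,y)$. Here $\Psi$ is a convergent Lie series, each term of which involves both $x$ and $y$. For small $x\in S$, the element $x'=\theta x*(-x)=\Delta x+\Psi(x,\Delta x)$ lies in $S$, and $\|x'\|\le2\|\Delta x\|$. Since $\theta$ is an automorphism, \eqref{lk} gives
\begin{align*}
\|\Delta\Psi(x,\Delta x)\|&=\|\Psi(\theta x,\theta\Delta x)-\Psi(x,\Delta x)\|\\
&\le C\big(\|\Delta x\|^2+\|x\|\|\Delta^2x\|\big)\le6C\|x\|\|\Delta^2x\|.
\end{align*}
Hence $\|\Delta x'\|\ge\|\Delta^2x\|/2$, and therefore
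$$\|x'\|\le2\lambda(x)\|x\|\le\|x\|/5,\qquad\lambda(x')\ge\lambda(x)/20.$$
Iterate the map $x\mapsto x'$, starting from an element with $\Delta x\ne0$. The ratio $\|x\|/\lambda(x)^{34}$ then takes arbitrarily small values. This is clear if $\lambda$ does not tend to $0$ along the sequence. If it does, note that each step multiplies the ratio by at most $2\cdot20^{34}\lambda(x)$. So we may fix $x\in S$ with $\lambda=\lambda(x)>0$ and $\|x\|\le c_0\lambda^{34}$, where $c_0$ is as small as we please.

\emph{Step 3: approximate halving.} Put $T=2-\theta-\theta^{-1}=-\theta^{-1}\Delta^2$ and $R=1-2T$. For every polynomial $p$,
$$\|p(T)\|\le C\|p\|_{C^1[0,1/4]}.$$
To see this, multiply $p(2-2\cos t)$ by a fixed smooth cutoff which is supported in $|t|\le1/2$ and equals $1$ near the spectrum of the isometry $\theta$. The product has an absolutely convergent Fourier series, whose norm is bounded by the $C^1$-norm. Consequently, for integers $m\ge1$ and $0\le j\le n$,
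\begin{equation}\label{ops}
\|R^m\|\le Cm,\qquad\|T^5R^m\|\le Cm^{-4},\qquad\Big\|\prod_{j<i\le n}(1-R^{im})\Big\|\le Cn^2m,
\end{equation}
where $n\ge1$. The map $\tau(z)=(2z)*(-\theta z)*(-\theta^{-1}z)$ preserves $S$ near $0$, and $\tau(z)=Tz+O(\|z\|^2)$. Given $z\in S$, put $y_0=0$ and
$$y_{j+1}=y_j*\tau\big(z*(-2y_j)\big)=Ry_j+Tz+O\big((\|z\|+\|y_j\|)^2\big).$$
Suppose that $m^3\|z\|$ is small. Induction on $j\le m$, using \eqref{ops}, gives $\|y_j\|\le Cm\|z\|$ and shows that $\beta_m(z):=y_m\in S$ satisfies
\begin{equation}\label{half}
\beta_m(z)=\tfrac12(1-R^m)z+O(m^4\|z\|^2).
\end{equation}

\emph{Step 4: the segment.} Let $m=\lceil C_0\lambda^{-4}\rceil$ with $C_0$ large, and take $c_0$ small in terms of $C_0$. Then $m^6\|x\|$ is small. Put $x_0=x$, $x_n=\beta_{nm}(x_{n-1})$ and $z_n=2^nx_n$. By \eqref{half},
$$z_n=(1-R^{nm})z_{n-1}+e_n,\qquad\|e_n\|\le C2^{-n}(nm)^4\|z_{n-1}\|^2.$$
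Solving this recursion with the last estimate in \eqref{ops} gives
$$\|z_n\|\le Cn^2m\Big(\|x\|+\sum_{j\le n}\|e_j\|\Big).$$
It follows by induction that $\|z_n\|\le2Cn^2m\|x\|$, that $\|e_n\|\le C'2^{-n}n^8m^6\|x\|^2$, and that \eqref{half} applies at every stage. Now
$$T^5z_n-T^5z_{n-1}=-T^5R^{nm}z_{n-1}+T^5e_n.$$
By \eqref{ops}, the sequence $T^5z_n$ therefore converges to some $\xi$ with
$$\|\xi-T^5x\|\le C\big(m^{-3}+m^6\|x\|\big)\|x\|.$$
On the other hand, \eqref{lk} gives $\|T^5x\|=\|\Delta^{10}x\|\ge c\lambda^{10}\|x\|$. By the choice of $C_0$ and $c_0$, we conclude that $\xi\ne0$.

Finally, the elements $w_n=\tau^5(x_n)$ lie in $S$, and $2^nw_n\to\xi$. For $t\in[0,1]$ the multiples $\lfloor t2^n\rfloor w_n\in S$ converge to $t\xi$. So $S$ contains a segment, a contradiction.
\end{proof}

\section{Groups of maps}\label{maps}

In this section $K$ is a simply connected compact Lie group with a bi-invariant Riemannian metric and Lie algebra $\fk$. Maps into $K$ are compared in the uniform metric.

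For compactly supported probability measures $\mu,\nu$ on a metric space, let $W(\mu,\nu)$ be the least $\varepsilon$ such that some coupling of $\mu$ and $\nu$ is supported on pairs at distance at most $\varepsilon$. By Strassen's theorem \cite{str}, it is the least $\varepsilon$ such that $\mu(F)\le\nu(F^\varepsilon)$ for all closed sets $F$, where $F^\varepsilon$ is the closed $\varepsilon$-neighborhood. Upper bounds on $W$ pass to mixtures, and to products with the maximum metric.

\begin{proposition}\label{cube}
There are compactly supported probability measures $\nu_N$ on $C([0,1]^m,K)$ such that $W(s\nu_N,\nu_N)\to0$ for every $s\in C([0,1]^m,K)$. In particular, this group is amenable.
\end{proposition}

We build a random map on a fine grid, one skeleton at a time, by rules which commute with constant translations. On each cell $s$ is nearly constant, so the rules nearly commute with $s$. The infinite homotopy groups of $K$ are the main obstacle. We control them by an auxiliary cochain, modelled on the differential characters of Cheeger and Simons \cite{cs}.

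\begin{lemma}\label{conn}
Let $\mu_n\to\mu$ weakly on a compact metric space. Suppose that the support $S$ of $\mu$ is connected and that each neighborhood of $S$ eventually contains the support of $\mu_n$. Then $W(\mu_n,\mu)\to0$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. The open $\varepsilon$-balls centered in $S$ have measure at least some $c>0$. For large $n$, the support of $\mu_n$ lies in $S^\varepsilon$ and $\mu_n(F)\le\mu(F^\varepsilon)+c$ for all closed $F$. Let $F$ be a non-empty closed subset of the support of $\mu_n$. Either $S\subset F^{3\varepsilon}$, or by connectedness some point of $S$ has distance exactly $2\varepsilon$ from $F$. In the second case $\mu(F^{3\varepsilon})\ge\mu(F^\varepsilon)+c$. In both cases $\mu_n(F)\le\mu(F^{3\varepsilon})$.
\end{proof}

Put $V_k=\pi_k(K)\otimes\R$, and let $\Lambda_k\subset V_k$ be the image of $\pi_k(K)$. It is a lattice, the map $\pi_k(K)\to\Lambda_k$ has finite kernel, and $V_1=0$. By the Cartan--Serre theorem \cite[Appendix]{mim}, the Hurewicz map is injective on $V_k$. Hence there is a closed bi-invariant $V_k$-valued $k$-form $\omega_k$ whose integral over a sphere is the class of that sphere in $\Lambda_k$. Regard $Y\in\fk$ as a right-invariant vector field. Then
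\begin{equation}\label{exact}
\iota_Y\omega_k\ \text{ is exact for all }Y\in\fk,
\end{equation}
because $\fk=[\fk,\fk]$ and Cartan's formulas give $\iota_{[Y,Z]}\omega_k=d\,\iota_Y\iota_Z\omega_k$.

From now on all maps and homotopies are Lipschitz. By smoothing, this does not affect extension problems or homotopy classes. For an oriented $k$-cube $\rho$, define the \emph{period} of a map $f$ and the \emph{flux} of a homotopy $H$ by
$$\per_\rho f=\int_\rho f^*\omega_k\in V_k,\qquad\fl_\rho H=\int_0^1\!\!\int_\rho\iota_{\partial_t}H^*\omega_{k+1}\,dt\in V_{k+1}.$$
Stokes' theorem gives
\begin{equation}\label{stokes}
\per_\rho H_1-\per_\rho H_0=\fl_{\partial\rho}H.
\end{equation}
Maps with the same boundary values have the same period modulo $\Lambda_k$. If two maps with bounded Lipschitz constants are at small distance $\varepsilon$, then the geodesic homotopy between them has flux $O(\varepsilon)$ through each cube, so their periods differ by $O(\varepsilon)$. In particular, periods and fluxes are continuous under uniform convergence with bounded Lipschitz constants.

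Fix $k\ge1$. Let $E$ be the space of pairs $e=(f,v)$ with $f\colon[0,1]^k\to K$ and $v\in V_{k+1}$, with the maximum metric. Let $E_L$ be the compact subset where $f$ is $L$-Lipschitz and $|v|\le L$. Write $(f,v)\sim(f',v')$ if some homotopy rel boundary from $f$ to $f'$ has flux $v'-v$. For $w\in V_{k+1}$ put $e+w=(f,v+w)$. Then $e+w\sim e$ if and only if $w\in\Lambda_{k+1}$.

A homotopy $h=(h_t)$ of maps $[0,1]^k\to K$ with $h_0=1$ acts on $E$ by
$$h\cdot(f,v)=\big(h_1f,\ v+\fl(h_tf)\big).$$
This is a bijection which commutes with translations by $V_{k+1}$. It induces a bijection on classes, by Stokes' theorem applied to $h_tH_r$ for a homotopy $H$ rel boundary. If a boundary map $b$ is close to $b_0$, we can transport fillings of $b_0$ to fillings of $b$ in this way. Namely, let $Z$ be the radial extension of $\log(bb_0^{-1})$ which vanishes at the center, and use $h^b_t=\exp(tZ)$.

\begin{lemma}\label{cell}
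For every $L$ there are $L'$ and probability measures $P_e$ on $E_{L'}$, indexed by $e\in E_L$, with the following properties.
\begin{enumerate}
\item $P_e$ depends only on the class of $e$, and its support lies in that class.
\item $P_{(gf,v)}=gP_{(f,v)}$ for constant $g\in K$.
\item The map $e\mapsto P_e$ is uniformly continuous for $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat the pairs with $f(0)=1$, and then to use (2) as a definition. Let $B$ be the space of classes of such pairs in $E_L$, with the quotient topology. Fix $\beta_0\in B$, with boundary map $b_0$. For small $r$, consider the pairs whose boundary map $b$ is within $r$ of $b_0$ and whose class is $h^b\cdot\beta_0+w$ for some $|w|<r$. As $\Lambda_{k+1}$ is discrete, $w$ is unique. The estimate for geodesic homotopies shows that these pairs form an open set on which $w$ is continuous. Such sets separate distinct classes. So $B$ is compact metrizable, and $b$ and $w$ are continuous functions near $\beta_0$.

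A \emph{section} is a continuous map $\sigma$ from an open subset of $B$ to some $E_M$, with $\sigma(\beta)\in\beta$. Every $e\in\beta_0$ lies on the section $\sigma_e(\beta)=h^{b(\beta)}\cdot e+w(\beta)$.

Any two sections defined at $\beta_0$ are homotopic through sections near $\beta_0$. Indeed, a homotopy together with its running flux joins any two elements of $\beta_0$ by a path $e_t$ inside $\beta_0$, and this gives the homotopy $\sigma_{e_t}$. A section $\sigma$ is joined to $\sigma_{\sigma(\beta_0)}$ by the geodesic homotopy with its running flux. The second coordinate arrives at the right value, since the discrepancy is a small element of $\Lambda_{k+1}$.

Choose finitely many sections $\sigma_i$ and continuous functions $a_i\colon B\to[0,2]$, supported in their domains, with $\max_ia_i=2$. For each ordered pair $(i,j)$, including $i=j$, choose finitely many local homotopies $\gamma_{ij\alpha}$ from $\sigma_i$ to $\sigma_j$. Choose also continuous functions $c_{ij\alpha}\colon B\to[0,1]$, supported in their domains, with $\max_\alpha c_{ij\alpha}=1$ on the intersection of the supports of $a_i$ and $a_j$. Put
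$$l_{ij\alpha}=\min\{(a_i-1)_+,\ a_j,\ c_{ij\alpha}\}.$$
Let $P_\beta$ be the normalized sum, over all $i,j,\alpha$, of the images of Lebesgue measure on $[0,l_{ij\alpha}(\beta)]$ under $\gamma_{ij\alpha}(\beta,\cdot)$.

Suppose $a_i(\beta)=2$. For each $j$ with $a_j(\beta)\ge1$, some $l_{ij\alpha}(\beta)$ equals $1$, so the support contains an arc from $\sigma_i(\beta)$ to $\sigma_j(\beta)$. Every arc that occurs at $\beta$, or at points arbitrarily near $\beta$, belongs to a homotopy starting at one of these $\sigma_j$. Hence the total mass before normalization is at least $1$, the support of $P_\beta$ is connected, and the support is upper semicontinuous in $\beta$. Clearly $P_\beta$ is weakly continuous. Lemma \ref{conn} gives (3).
\end{proof}

Let $X=[0,N]^m$, subdivided into unit cubes. A \emph{state of level $k$} is a pair $\xi=(\phi,u)$, where $\phi\colon X^{(k)}\to K$ and $u\in C^k(X;V_{k+1})$, such that some extension $\bar\phi$ of $\phi$ to $X$ satisfies
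$$\per_\sigma\bar\phi=du(\sigma)\quad\text{for all $(k+1)$-cells }\sigma.$$
For $k\ge1$, a state gives an element of $E$ on each $k$-cell. It is \emph{$L$-bounded} if these all lie in $E_L$. We use the maximum metric on pairs $(\phi,u)$, and we put $s(\phi,u)=(s\phi,u)$ for $s\colon X\to K$. At level $0$ we have $u=0$; every $\phi$ gives a state, which we count as bounded.

A \emph{prolongation} of a state $\xi=(\phi,u)$ of level $k-1$ is a state $(\psi,v)$ of level $k$ such that $\psi$ extends $\phi$ and $\per_\rho\psi=du(\rho)$ for all $k$-cells $\rho$. By homotopy extension and \eqref{stokes}, we obtain another prolongation if we replace the pair on each cell by an equivalent one. Let $\mathcal T_\xi$ be the set of prolongations modulo this equivalence. The cocycles $Z^k(X;V_{k+1})$ act on it by translating $v$.

\begin{lemma}\label{classes}
The set $\mathcal T_\xi$ is non-empty and consists of finitely many orbits, each with stabilizer $Z^k(X;\Lambda_{k+1})$. If $\xi$ is $L$-bounded, then every class has an $M$-bounded representative, where $M$ does not depend on $N$ or $\xi$.
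\end{lemma}

\begin{proof}
The $(k+1)$-periods of $\bar\phi$ form a cocycle. Since $X$ is contractible, this cocycle equals $dv$ for some $v$, and $(\bar\phi|_{X^{(k)}},v)$ is a prolongation. The $k$-periods of a prolongation $\psi$ are prescribed, so there are only finitely many possibilities for its homotopy class rel $X^{(k-1)}$. If $(\psi,v)$ and $(\psi,v')$ are both prolongations, then $d(v'-v)$ is a $\Lambda_{k+1}$-valued cocycle. So $v'-v$ is the sum of a $\Lambda_{k+1}$-valued cochain and a $V_{k+1}$-valued cocycle. Thus each homotopy class contributes one orbit, and the stabilizer is as stated.

The last claim concerns a single cell. The possible boundary maps form a precompact set, so it suffices by transport to treat finitely many of them. For each of these, the fillings with bounded period fall into finitely many homotopy classes. Finally, $v$ may be reduced modulo $\Lambda_{k+1}$.
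\end{proof}

The orbits are compact tori. Give them equal mass, and use Haar measure on each. For $L$-bounded $\xi$, define a random prolongation as follows. Choose a class in $\mathcal T_\xi$ by this measure. Then sample independently on the $k$-cells by Lemma \ref{cell}, applied with a constant that is large in terms of $L$ and $M$. Let $Q_\xi$ be the resulting law. Its support is a compact set of $L'$-bounded states, where $L'$ is independent of $N$.

\begin{lemma}\label{couple}
Let $s=\exp(fY)$, where $Y\in\fk$, $|Y|\le1$, and $f\colon X\to\R$ is $\delta$-Lipschitz. Let $\xi,\xi'$ be $L$-bounded states of level $k-1$ with $d(s\xi,\xi')\le\varepsilon$. Then $W(sQ_\xi,Q_{\xi'})$ tends to $0$ with $\varepsilon+\delta$, uniformly in $N$, $s$, $\xi$ and $\xi'$.
\end{lemma}

\begin{proof}
Write $\xi=(\phi,u)$ and $\xi'=(\phi',u')$. Extend $\log(\phi'(s\phi)^{-1})$ radially over successive skeleta to a map $Z\colon X\to\fk$. Then $|Z|\le\varepsilon$, and $Z$ has bounded Lipschitz constant on each cell. Let $h$ be the homotopy $\exp(tfY)$ followed by $\exp(tZ)s$. Then $h_1\phi=\phi'$.

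By \eqref{exact}, choose $\lambda$ depending linearly on $Y$ with $d\lambda=\iota_Y\omega_{k+1}$. Define $z\in C^{k-1}(X;V_{k+1})$ by
$$z(\tau)=\int_0^1\!\!\int_\tau f\cdot\big(\exp(tfY)\phi\big)^*\lambda\,dt.$$
For a prolongation $(\psi,v)$ of $\xi$, put
$$\Theta(\psi,v)=\big(h_1\psi,\ v+\fl(h_t\psi)-dz\big).$$
By \eqref{stokes} this is a state. The map $\Theta$ respects equivalence and commutes with translations by cocycles.

Suppose that $(\psi,v)$ is $M$-bounded. The homotopy $\Psi_t=\exp(tfY)\psi$ satisfies
$$\iota_{\partial_t}\Psi^*\omega_{k+1}=f\,d(\Psi_t^*\lambda)=d(f\,\Psi_t^*\lambda)-df\wedge\Psi_t^*\lambda.$$
So its flux through a $k$-cell $\rho$ is $dz(\rho)+O(\delta)$. The second half of $h$ contributes flux $O(\varepsilon)$. Let $s_\rho$ be a value of $s$ on $\rho$. We conclude that on $\rho$,
\begin{equation}\label{close}
d\big(\Theta(\psi,v),\,(s_\rho\psi,v)\big)=O(\varepsilon+\delta),
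\end{equation}
and that both pairs are bounded in terms of $L$ and $M$.

It follows that $\per_\rho(h_1\psi)=du(\rho)+O(\varepsilon+\delta)=du'(\rho)+O(\varepsilon+\delta)$. But $\per_\rho(h_1\psi)$ and $du'(\rho)$ are both periods of fillings of $\phi'|_{\partial\rho}$, so they agree modulo $\Lambda_k$. Hence they are equal once $\varepsilon+\delta$ is small. By \eqref{stokes}, the change $\per_\rho(h_1\psi)-\per_\rho\psi$ depends only on $\phi$. So $\Theta$ and its inverse exchange the prolongations of $\xi$ and of $\xi'$. Thus $\Theta$ induces a measure-preserving bijection $\mathcal T_\xi\to\mathcal T_{\xi'}$.

Couple the two random classes by this bijection. The claim now follows cell by cell from \eqref{close} and Lemma \ref{cell}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cube}]
Let $\mu_0$ be Haar measure on the maps $X^{(0)}\to K$. It is invariant under every $s$. Define $\mu_k=\int Q_\xi\,d\mu_{k-1}(\xi)$. Lemma \ref{couple} with $f=0$ shows that $Q_\xi$ is continuous in $\xi$. So $\mu_k$ is well defined and has compact support, and its support consists of states with a bound independent of $N$. By induction on $k$, the same lemma shows that $W(s\mu_k,\mu_k)\to0$ as $\delta\to0$, uniformly in $N$.

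Obtain $\nu_N$ from $\mu_m$ by forgetting the cochain and rescaling $X$ to $[0,1]^m$. Then $W(s\nu_N,\nu_N)\to0$ whenever $s=\exp(fY)$ with $f$ Lipschitz. The elements $s$ with this property form a closed subgroup. The group $C([0,1]^m,K)$ is connected, and each element near the identity is a product of maps $\exp(f_iY_i)$ with $f_i$ continuous. So this subgroup is everything. Any cluster point of the $\nu_N$ is an invariant mean on the bounded uniformly continuous functions.
\end{proof}

\section{Lie algebras in type I algebras}\label{lie}

An \emph{action} of a real Banach--Lie algebra $\fm$ on a compact convex set $\mathcal C$ is a jointly continuous family of affine homeomorphisms $\alpha_x$, $x\in\fm$, such that each $t\mapsto\alpha_{tx}$ is a one-parameter group and $\alpha_{x*y}=\alpha_x\alpha_y$ near $0$. Call $\fm$ \emph{amenable} if every action on a non-empty $\mathcal C$ has a fixed point.

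The stabilizer of a point is a closed subalgebra. The fixed set of a closed ideal $\fI$ carries an action of $\fm/\fI$. With compactness and the Markov--Kakutani theorem, these two observations give the following rules.
\begin{itemize}
\item Abelian algebras are amenable, and amenability is stable under extensions.
\item If $\fm$ has a dense subset each of whose finite subsets lies in a continuous image of an amenable algebra, then $\fm$ is amenable.
\item The closed span of a family of amenable closed ideals is amenable. So there is a largest amenable closed ideal, and the quotient by it has no non-zero amenable closed ideal.
\end{itemize}

\begin{lemma}\label{model}
If $U$ is locally compact and $\fk$ is compact simple, then $C_0(U,\fk)$ is amenable.
\end{lemma}

\begin{proof}
Let $K$ be simply connected with Lie algebra $\fk$. Let $G_0\subset C([-1,1]^m,K)$ consist of the maps with $g(0)=1$. The retraction $g\mapsto g\,g(0)^{-1}$ onto $G_0$ is Lipschitz and commutes with left translation by $G_0$. So $G_0$ is amenable by Proposition \ref{cube}. It is a contractible Banach--Lie group, so every action of its Lie algebra integrates to $G_0$. Hence that Lie algebra is amenable. Every finite subset of $C_0(U,\fk)$ lies in its image under pull-back along some map $U\to[-1,1]^m$ which vanishes at infinity, for a suitable $m$.
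\end{proof}

\begin{lemma}\label{bounded}
Let $\fh$ be a Banach--Lie algebra and $\Sigma$ a set of homomorphisms $\fh\to\mathfrak u(n)$. Suppose that $p(X)=\sup_{\rho\in\Sigma}\|\rho(X)\|$ satisfies
\begin{equation}\label{ideal}
p(X)\le C\|X\|\quad\text{and}\quad\|[X,Y]\|\le Cp(X)\|Y\|.
\end{equation}
Then $\fh$ is amenable.
\end{lemma}

\begin{proof}
A subalgebra of a compact Lie algebra is an orthogonal sum of simple ideals and central lines. Call the corresponding quotients of a homomorphism its \emph{components}. Replace $\Sigma$ by the set of components of its members. Then it consists of surjections onto $\R$ or onto algebras from a finite list of compact simple ones, with their Killing norms. This replaces $p$ by an equivalent seminorm, since a simple algebra has only finitely many representations of a given dimension.

We induct on the largest dimension $D$ of a target. If $D=1$, then $p$ vanishes on commutators, and $\fh$ is nilpotent by \eqref{ideal}. Let $D>1$. The kernel of $p$ is central, so we may assume that $p$ is a norm. Let $\widehat\fh$ be the completion for $p$. By \eqref{ideal}, $[\widehat\fh,\fh]\subset\fh$, with the same estimate.

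Add to $\Sigma$ all compositions of its members with automorphisms of their targets. Let $\bar\Omega$ be the pointwise closure of the set of members with $D$-dimensional target. It is compact, and the surjective homomorphisms form an open subset $\Omega$. The automorphism group of each target acts freely on the corresponding part of $\Omega$. The quotient $B$ is locally compact, and $\Omega\to B$ has local sections \cite{gle}. Let $\Sigma'$ consist of the members of $\Sigma$ with smaller target, together with the components of the members of $\bar\Omega\setminus\Omega$. Let $p'$ be the associated seminorm. Then $p'\le Cp$, and $|\rho(X)|\le Cp'(X)$ for $\rho\in\bar\Omega\setminus\Omega$.

We regard elements of $\widehat\fh$ as functions on $\Omega\cup\Sigma'$, and we extend functions on $B$ by zero to $\Sigma'$. We claim that $\widehat\fh$ is stable under multiplication by $C_0(B)$. By Formanek \cite{for}, there is a non-commutative polynomial without constant term which is scalar-valued and not identically zero on real $D\times D$ matrices. It vanishes on smaller matrices, as one sees by placing them in a corner. Evaluate it on operators from the associative algebra generated by $\ad\fh$. The result acts at each $\rho\in\bar\Omega$ as a scalar. This scalar vanishes off $\Omega$, because the target is then a direct sum of smaller modules. So the result acts on $\widehat\fh$ as multiplication by a function in $C_0(B)$. These functions vanish nowhere simultaneously and separate points. Indeed, $\ad\fk$ generates $\operatorname{End}(\fk)$, and if $\rho,\rho'\in\Omega$ have different images in $B$, then $\rho(\ker\rho')=\fk$. The Stone--Weierstrass theorem proves the claim.

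Every point of $B$ has a relatively compact neighborhood $U$ with a section over $\bar U$, along which some $X_1,\dots,X_D\in\fh$ form a basis of the target $\fk$. By the claim, $\widehat\fh$ contains $C_0(U,\fk)$. Since $\fk=[\fk,\fk]$, every $\xi\in C_0(U,\fk)$ can be written as $\sum_i[\xi_i,X_i]$ with $\xi_i\in C_0(U,\fk)$ and $p(\xi_i)\le C_Up(\xi)$. Hence $\xi\in\fh$ and $\|\xi\|\le C_U'p(\xi)$. So $C_0(U,\fk)$ is a closed ideal of $\fh$, and it is amenable by Lemma \ref{model}. Let $\fI$ be the closed span of these ideals. It is amenable, and $\Sigma'$ vanishes on it.

Let $X\in\fh$ and $\varepsilon>0$. The set where $|\rho(X)|\ge Cp'(X)+\varepsilon$ is a compact subset of $\Omega$. Choose $\phi\in C_c(B)$ with values in $[0,1]$ and equal to $1$ on its image. Then $\phi X\in\fI$ by a partition of unity, and $p(X-\phi X)\le C'p'(X)+\varepsilon$. It follows that $\fh/\fI$ satisfies \eqref{ideal} for $\Sigma'$. By induction it is amenable, and hence so is $\fh$.
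\end{proof}

To pass to infinite-dimensional representations, we cut a commutator into a small part and a part of bounded rank. This is a use of Arveson's spectral subspaces; see \cite[Section 8.1]{ped}.

\begin{lemma}\label{cut}
Let $\fL$ be a closed Lie algebra of skew-adjoint elements of $A$. For $X,Y\in\fL$ and $a>0$ there is $Z_a\in\fL$ with the following properties.
\begin{enumerate}
\item $\|[X,Y]-Z_a\|\le Ca\|Y\|$, where $C$ is absolute.
\item For every representation $\pi$ we have $P\pi(Z_a)P=0$, where $P$ is the spectral projection of $|\pi(X)|$ for $[0,a/2)$.
\end{enumerate}
In particular, for every ideal $I$,
\begin{equation}\label{quot}
\operatorname{dist}([X,Y],\fL\cap I)\le2C\|X\|_{A/I}\|Y\|.
\end{equation}
\end{lemma}

\begin{proof}
Fix a real odd Schwartz function $\kappa$ with $\int\kappa(t)e^{it\lambda}\,dt=i\lambda$ for $|\lambda|\le2$. Put
$$Z_a=[X,Y]-a\int\kappa(t)\,e^{tX/a}Ye^{-tX/a}\,dt.$$
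This lies in $\fL$ and satisfies (1). On the corner cut out by $P$, the operator $\ad\pi(X)/a$ has spectrum in $i[-1,1]$, which gives (2). If $a>2\|X\|_{A/I}$, then $P=1$ in every representation of $A/I$, so $Z_a\in I$.
\end{proof}

\begin{proposition}\label{liealg}
If $A$ is of type I, then every closed Lie algebra $\fL$ of skew-adjoint elements of $A$ is amenable.
\end{proposition}

\begin{proof}
Let $\fI$ be the largest amenable closed ideal of $\fL$. Then $\fL/\fI$ has trivial center. Consider the ideals $I$ of $A$ with $\fL\cap I\subset\fI$. Let $X\in\fL$ lie in the closure of the union of a chain of such ideals. By \eqref{quot}, $[X,\fL]\subset\fI$, and so $X\in\fI$. Hence there is a maximal such ideal $I$. If $I=A$, we are done.

Let $\mathfrak F$ be the set of elements of $\fL$ whose rank is bounded over the irreducible representations of $A/I$. It is a Lie ideal. Let $\fh_0$ be the closed Lie algebra generated by finitely many elements of $\mathfrak F$. In each irreducible representation of $A/I$, it is supported on the sum of the ranges of the generators, which has dimension at most some fixed $n$. So $\fh=\fh_0/(\fh_0\cap I)$ has a family of homomorphisms to $\mathfrak u(n)$ with $p(X)=\|X\|_{A/I}$. Inequality \eqref{quot} for $\fh_0$ gives \eqref{ideal}. Thus $\fh$ is amenable, and it maps continuously to $\fL/\fI$. It follows that the closure of the image of $\mathfrak F$ in $\fL/\fI$ is an amenable ideal. Therefore $\mathfrak F\subset\fI$.

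If $I\ne A$, choose $J\supsetneq I$ such that $J/I$ has continuous trace. Let $X\in\fL\cap J$, $Y\in\fL$ and $a>0$. Modulo $I$, the element $X$ is a limit of elements of bounded rank. So the projection $1-P$ in Lemma \ref{cut} has bounded rank over the irreducible representations of $A/I$. Hence $Z_a\in\mathfrak F\subset\fI$. Letting $a\to0$ gives $[X,Y]\in\fI$, and so $X\in\fI$. This contradicts the maximality of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to show that (1) implies (2). Let $G\subset U(A)$ be a closed subgroup with Lie algebra $\fL$, and let it act on a non-empty compact convex set. By Proposition \ref{liealg}, the set $\mathcal C_1$ of points fixed by $\exp\fL$ is non-empty. It is $G$-invariant. By Proposition \ref{cartan}, the group $G_r$ generated by the elements with $\ell(g)<r$ acts on $\mathcal C_1$ through an abelian quotient. So its fixed set $\mathcal C_2\subset\mathcal C_1$ is non-empty, and it is again $G$-invariant. By Proposition \ref{margulis}, the group $G/G_r$ is amenable as a discrete group. Hence it fixes a point of $\mathcal C_2$.
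\end{proof}

\section{Chu duality}

For a group $G$ and $n\in\N$, put
$$d_n(g,h)=\sup\{\|\pi(g)-\pi(h)\|:\pi\colon G\to U(n)\}.$$

\begin{corollary}\label{dn}
Every group is amenable for the topology defined by $d_n$.
\end{corollary}

\begin{proof}
The direct sum of all $n$-dimensional representations maps $G$ to the unitary group of an algebra $M_n(\ell^\infty)$, and it induces $d_n$. This algebra is of type I.
\end{proof}

Corollary \ref{folner} follows from the topological F\o lner criterion of Schneider and Thom \cite[Theorem 4.5]{st}.

Now let $G$ be locally compact, and let $G^x$ be the disjoint union of the spaces of continuous homomorphisms $G\to U(n)$. Chu \cite{chu} defined a group $G^{xx}$ of maps which assign to each $\pi\in G^x$ a unitary matrix of the same size. It carries the pointwise product and the topology of uniform convergence on compact sets. The group $G$ satisfies \emph{Chu duality} if the evaluation map $G\to G^{xx}$ is an isomorphism of topological groups. Thom \cite{thom} showed that a finitely generated discrete group with this property is virtually abelian. Without discreteness or finite generation we obtain the following.

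\begin{corollary}
For every locally compact group $G$, every subgroup of $G^{xx}$ is amenable. In particular, a locally compact group which satisfies Chu duality is amenable.
\end{corollary}

\begin{proof}
A compact subset of $G^x$ involves only finitely many dimensions. So it defines a homomorphism from $G^{xx}$ to the unitary group of a type I algebra. By Theorem \ref{main}, a given subgroup is amenable for the resulting pseudo-metric. These pseudo-metrics form a directed family which defines the topology. Every bounded uniformly continuous function is a uniform limit of functions which are Lipschitz for one of them. By compactness, there is a mean which is invariant on all these functions.
\end{proof}

The convergent sequences of \cite{thom} also persist in infinite dimensions.

\begin{corollary}
Let $G$ be a group which is not elementary amenable. Let $\pi_1,\pi_2,\dots$ be unitary representations of $G$, each of which generates a $C^*$-algebra of type I. Then there are non-trivial elements $g_n\in G$ with $\|\pi_j(g_n)-1\|\to0$ for every $j$.
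\end{corollary}

\begin{proof}
The representation $\pi_1\oplus\dots\oplus\pi_n$ generates a type I algebra. By Theorem \ref{main}(3), it is not an isomorphism onto a discrete group. So it sends some non-trivial $g_n$ to within $1/n$ of the identity.
\end{proof}

\begin{remark}
In Theorem \ref{main}(3), one cannot replace elementary amenable by virtually abelian, or even by virtually solvable. The shift and a transposition generate a discrete group of permutation operators on $\ell^2(\Z)$ which contains every finite symmetric group. The $C^*$-algebra that it generates is an extension of $C(S^1)$ by the compact operators, and so it is of type I.
\end{remark}

\begin{remark}
The proof uses compactness throughout. It gives no bound on the size of the sets $\Phi$ in Corollary \ref{folner}, nor on the length of the words in them.
\end{remark}

\end{document}
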